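\documentclass[11pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand\sO{{\mathcal O}}
\newcommand\sF{{\mathcal F}}
\newcommand\ba{{\mathbf a}}
\newcommand\bb{{\mathbf b}}
\newcommand\bd{{\mathbf d}}
\newcommand\bu{{\mathbf u}}
\newcommand\one{{\mathbf 1}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}

\title{On Fulton's question on the syzygies of flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a tensor product of $p$ ample line bundles on a complex flag variety $G/P$ of any type satisfies property $(N_{p+1})$. In arbitrary characteristic, and on all Schubert varieties, we obtain $(N_p)$. This answers a question of W. Fulton.
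\end{abstract}

\maketitle

Let $X=G/P$ be a complex flag variety and $L$ an ample line bundle on it. Then $L$ embeds $X$ as a projectively normal variety, and by a theorem of Kostant the ideal of the image is generated by quadrics. Its coordinate ring is even a Koszul algebra \cite{IM}, \cite{Be}. Much less is known about the relations among the quadrics. One says that $L$ has property $(N_p)$ when the minimal resolution of the ideal starts with $p$ linear steps. Thus Kostant's theorem is $(N_1)$, while $(N_2)$ asks that linear syzygies generate all the relations among the quadrics. M. Green proved that $\sO_{\mathbb P^n}(p)$ satisfies $(N_p)$ \cite{Gr2}, and W. Fulton asked for an extension to homogeneous varieties, see \cite[\S4]{EL} and \cite{Ma}: does $L^p$ satisfy $(N_p)$ on every $G/P$? L. Manivel gave a positive answer in type $A$ \cite{Ma}, and Z. Jiang found linear bounds for the other classical types \cite{Ji}. The general theorems of \cite{EL} and \cite{HSS} apply in every type, but require a power which depends on $X$.

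We prove that any tensor product of $p\geq1$ ample line bundles on $X$, equal or not, satisfies $(N_{p+1})$, Theorem \ref{main}. This is one step more than Fulton's question asks for. In particular, \emph{every} ample line bundle on \emph{every} complex flag variety satisfies $(N_2)$, and here $(N_2)$ cannot be replaced by $(N_3)$. The proof makes no distinction between types and has two parts. In the first, we obtain the vanishing of twisted Koszul cohomology on a product of projective spaces from the surjectivity of multiplication maps for exterior powers of a kernel bundle, and we carry it over to $X$ along a resolution of the Cox ring, Theorem \ref{twisted}. This part works in any characteristic and for Schubert varieties. Combined with duality, it also locates the end of the row of weight $\dim X-1$ in the Betti table, Corollary \ref{end}. The second part deals with the line bundles of degree one on some line, for which the first gives nothing beyond Kostant's theorem. Here we use an identity between Casimir operators on a fourth tensor power, Theorem \ref{N2}.

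The transfer along a resolution is a multigraded and twisted form of an argument of W. Bruns, A. Conca and T. R\"omer \cite[Theorem 5.2]{BCR1}. For the powers $L^p$, $p\geq2$, of a single line bundle, the result can already be deduced by combining their theorem with the Koszul property, although we have not seen this consequence recorded. Their theorem does not apply to line bundles which are not powers. The operator in the second part is modelled on the lowering operators of the Borcherds superalgebra which is Koszul dual to the coordinate ring \cite{CP}, and on the freeness theorem of \cite{Ju}. We verify its properties directly.

The ground field is algebraically closed. From \S\ref{casimir} on it is the field of complex numbers.

\section{Preliminaries}

\subsection{Koszul cohomology and property $(N_p)$}
Let $Z$ be a projective variety, $L$ a globally generated line bundle, $V:=H^0(Z,L)$, and $B$ another line bundle. The group $K_{p,q}(Z,B;L)$ is the homology of the Koszul complex
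\[
\wedge^{p+1}V\otimes H^0(B\otimes L^{q-1})\xrightarrow{\ \partial\ }
\wedge^{p}V\otimes H^0(B\otimes L^{q})\xrightarrow{\ \partial\ }
\wedge^{p-1}V\otimes H^0(B\otimes L^{q+1}).
\]
We omit $B$ when it is trivial. Property $(N_p)$ for $L$ means that $K_{i,q}(Z,L)=0$ for all $i\leq p$ and $q\geq2$. It is a statement about twisted groups of weight one, since
\begin{equation}\label{shift}
K_{i,q}(Z,L)\,=\,K_{i,1}(Z,L^{q-1};L).
\end{equation}
Let $M_L$ be the kernel of the evaluation map $V\otimes\sO_Z\to L$. From the exact sequence
\begin{equation}\label{wedge}
0\longrightarrow\wedge^{p+1}M_L\longrightarrow\wedge^{p+1}V\otimes\sO_Z\longrightarrow\wedge^pM_L\otimes L\longrightarrow0
\end{equation}
we get
\begin{equation}\label{H1}
K_{p,1}(Z,B;L)\,\simeq\,H^1(Z,\wedge^{p+1}M_L\otimes B)\qquad\mbox{if }H^1(Z,B)=0.
\end{equation}

\subsection{Flag varieties and Koszul algebras}\label{flag}
Let $G$ be a simply connected semisimple group, $P\neq G$ a reduced parabolic subgroup, and $X=G/P$. The Picard group of $X$ has a basis $A_1,\ldots,A_s$ given by fundamental weights, dual to the Schubert lines $\ell_1,\ldots,\ell_s$. For $\bd\in\mathbb Z^s$ we set
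\[
A^{\bd}:=A_1^{d_1}\otimes\cdots\otimes A_s^{d_s},\qquad e(A^\bd):=\min_j d_j,\qquad |\bd|:=d_1+\cdots+d_s.
\]
A line bundle $L$ is nef, equivalently globally generated, if $e(L)\geq0$. It is a tensor product of $p\geq 1$ ample line bundles if and only if $e(L)\geq p$. Vectors are compared componentwise, and $\one:=(1,\ldots,1)$. We count $X$ among its own Schubert varieties.

A standard graded algebra is \emph{Koszul} if the ground field has a linear free resolution over it. We shall use the following known results.

\begin{theorem}\label{koszul}\
\begin{itemize}
\item[(i)] \textup{(Inamdar--Mehta \cite{IM}, Bezrukavnikov \cite{Be}; see \cite[\S3.5]{BK})} Let $Z\subset X$ be a Schubert variety and let $L_1,\ldots,L_m$ be globally generated line bundles on $X$. Then the ring
$\bigoplus_{\ba\in\mathbb N^m}H^0(Z,L_1^{a_1}\otimes\cdots\otimes L_m^{a_m})$, graded by $|\ba|$, is standard graded and Koszul.

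\item[(ii)] \textup{(Backelin, Kempf, Avramov--Conca--Iyengar; see \cite{ACI})} Let $R=S/I$ be a commutative Koszul algebra over a field $\Bbbk$, with $S=\Sym R_1$. Then $\Tor^S_i(R,\Bbbk)_j=0$ for $j>2i$, and $\Tor_2^S(R,\Bbbk)_4$ is spanned by products of elements of $\Tor_1^S(R,\Bbbk)_2$. In particular, the kernel of $S\otimes I_2\to I$ is generated by its linear part and by the Koszul relations $f\otimes g-g\otimes f$, with $f,g\in I_2$.
\end{itemize}
\end{theorem}

\subsection{Products of projective spaces}
Let $Y=\mathbb P^{n_1}\times\cdots\times\mathbb P^{n_s}$. A coherent sheaf $\sF$ on $Y$ is called \emph{regular} if $H^i(Y,\sF(-\bu))=0$ for all $i>0$ and all $\bu\in\mathbb N^s$ with $|\bu|=i$. By the K\"unneth formula $\sO_Y$ is regular.

\begin{theorem}\label{product}\
\begin{itemize}
\item[(i)] \textup{(Maclagan--Smith, Hering--Schenck--Smith; see \cite[Theorem 2.1]{HSS})} If $\sF$ is regular and $\ba\in\mathbb N^s$, then $\sF(\ba)$ is regular and the multiplication map
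$H^0(\sO_Y(\ba))\otimes H^0(\sF)\to H^0(\sF(\ba))$ is surjective.

\item[(ii)] \textup{(Bruns--Conca--R\"omer \cite{BCR2})} In characteristic zero, if $d\geq1$ and $\bd\geq d\one$, then $\sO_Y(\bd)$ satisfies $(N_{d+1})$.
\end{itemize}
\end{theorem}

\section{Linear syzygies of flag varieties}

We first prove a vanishing theorem for $K_{p,1}(X,B;L)$ in which the range of $p$ depends only on $B$. By \eqref{shift} it gives all the vanishings required by Theorem \ref{main} except one. The remaining group is treated separately for $e(L)=1$ and for $e(L)\geq2$.

\subsection{Sufficient conditions for the vanishing of $K_{p,1}$}
We start on $Y$. The next lemma is a twisted version of the bounds of \cite{Gr2} and \cite{HSS}, and we include its proof in the form we need.

\begin{lemma}\label{ambient}
Let $\bd\geq\one$, $p\geq0$ and $\bb\geq p\one$. Then $K_{p,1}\big(Y,\sO_Y(\bb);\sO_Y(\bd)\big)=0$.
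\end{lemma}

\begin{proof}
Set $V:=H^0(\sO_Y(\bd))$, $M:=M_{\sO_Y(\bd)}$ and $\sF_p:=(\wedge^pM)(p\one)$. Suppose that $\sF_p$ is regular. By Theorem \ref{product} (i) the multiplication map
\[
V\otimes H^0\big((\wedge^pM)(\bb)\big)\longrightarrow H^0\big((\wedge^pM)(\bb+\bd)\big)
\]
is surjective for all $\bb\geq p\one$. Its target is the space of Koszul cycles in $\wedge^pV\otimes H^0(\sO_Y(\bb+\bd))$. Its image consists of boundaries, because $vz=\partial(v\wedge z)$ for $v\in V$ and $z$ a cycle. Hence the lemma holds for this $p$, and \eqref{H1} gives
\begin{equation}\label{step}
H^1\big((\wedge^{p+1}M)(\bb)\big)=0\qquad\mbox{for all }\bb\geq p\one.
\end{equation}

Since $\sF_0=\sO_Y$, it remains to deduce that $\sF_{p+1}$ is regular. Let $\bu\in\mathbb N^s$ with $|\bu|=i>0$. For $i=1$ the group $H^1(\sF_{p+1}(-\bu))$ vanishes by \eqref{step}. For $i\geq2$ the sequence \eqref{wedge} yields an exact sequence
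\[
H^{i-1}\big(\sF_p(\bd+\one-\bu)\big)\longrightarrow H^i\big(\sF_{p+1}(-\bu)\big)\longrightarrow
\wedge^{p+1}V\otimes H^i\big(\sO_Y((p+1)\one-\bu)\big).
\]
The group on the right is zero as $\sO_Y((p+1)\one)$ is regular. Write $\bu=\bu'+\bu''$ in $\mathbb N^s$ with $|\bu''|=1$. Then $\sF_p(\bd+\one-\bu'')$ is regular and $|\bu'|=i-1$, so the group on the left is zero too.
\end{proof}

Now let $Z\subset X$ be a Schubert variety, and set
\[
R:=\bigoplus_{\ba\in\mathbb N^s}H^0(Z,A^\ba),\qquad S:=\bigotimes_{j=1}^s\Sym H^0(Z,A_j),\qquad Y:=\prod_{j=1}^s\mathbb PH^0(Z,A_j)^*.
\]
Thus $S_\ba=H^0(\sO_Y(\ba))$ for $\ba\in\mathbb N^s$. By Theorem \ref{koszul}, $R$ is a quotient of $S$, and its minimal $\mathbb Z^s$-graded free resolution $F_\bullet$ has $F_0=S$ and satisfies:
\begin{equation}\label{2i}
F_i\ \mbox{ is a direct sum of modules }S(-\ba)\mbox{ with }\ba\in\mathbb N^s,\ |\ba|\leq2i.
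\end{equation}
Fix $\bd\geq\one$ and put $V:=S_\bd$. For a graded $S$-module $N$, we denote by $H_p(N,\bb)$ the homology of
\[
\wedge^{p+1}V\otimes N_\bb\longrightarrow\wedge^pV\otimes N_{\bb+\bd}\longrightarrow\wedge^{p-1}V\otimes N_{\bb+2\bd}.
\]
For $\bb\in\mathbb N^s$ we have $H_p(S,\bb)=K_{p,1}(Y,\sO_Y(\bb);\sO_Y(\bd))$.

\begin{lemma}\label{transfer}
Let $\bb\in\mathbb N^s$. Assume that $H_{p-i}(S,\bb+i\bd-\ba)=0$ for all $0\leq i\leq p$ and all summands $S(-\ba)$ of $F_i$. Then $K_{p,1}(Z,A^\bb;A^\bd)=0$.
\end{lemma}

\begin{proof}
Cut the resolution into short exact sequences $0\to N_{i+1}\to F_i\to N_i\to0$, with $N_0=R$. They induce exact sequences
\[
H_{p-i}(F_i,\bb+i\bd)\longrightarrow H_{p-i}(N_i,\bb+i\bd)\longrightarrow H_{p-i-1}\big(N_{i+1},\bb+(i+1)\bd\big).
\]
The first term vanishes for $0\leq i\leq p$ by hypothesis, and the last one vanishes for $i=p$. Therefore $H_p(R,\bb)=0$.

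The map $V\to H^0(Z,A^\bd)$ is surjective and its kernel $V'$ acts by zero on $R$. After choosing a splitting, the Koszul complex of $R$ with respect to $V$ becomes the tensor product of its Koszul complex with respect to $H^0(Z,A^\bd)$ and of $\wedge^\bullet V'$, the latter with zero differential. Hence $K_{p,1}(Z,A^\bb;A^\bd)$ is a direct summand of $H_p(R,\bb)$.
\end{proof}

\subsection{Twisted Koszul cohomology of Schubert varieties}
The two lemmas answer Fulton's question in any characteristic.

\begin{theorem}\label{twisted}
Let $Z\subset X=G/P$ be a Schubert variety. Let $L$ be an ample and $B$ a nef line bundle on $X$. Then
\[
K_{p,1}(Z,B;L)\,=\,0\qquad\mbox{for }p\leq e(B).
\]
Consequently $K_{p,q}(Z,L)=0$ for $q\geq2$ and $p\leq(q-1)\,e(L)$, and $L|_Z$ satisfies $(N_{e(L)})$.
\end{theorem}

\begin{proof}
Write $B=A^\bb$ and $L=A^\bd$, and set $b:=e(B)$ and $d:=e(L)$. If $S(-\ba)$ is a summand of $F_i$, then \eqref{2i} gives
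\begin{equation}\label{ineq}
\bb+i\bd-\ba\ \geq\ \big(b-i+i(d-1)\big)\one.
\end{equation}
As $d\geq1$ and $b\geq p$, the right-hand side is at least $(p-i)\one$. By Lemma \ref{ambient} the hypothesis of Lemma \ref{transfer} is satisfied. The last assertions follow from \eqref{shift}.
\end{proof}

\subsection{The relations among Kostant's quadrics}\label{casimir}
From now on we work over $\mathbb C$. We begin with a criterion for $(N_2)$ which is valid for any Koszul algebra. In this subsection $R=S/I$ is a commutative Koszul algebra, $V:=R_1$, $S:=\Sym V$ and $W:=V^*$. We identify $S_2^*$ with the space of symmetric tensors in $W\otimes W$, and we write
\[
S_2^*\,=\,C\oplus J,
\]
where $C:=R_2^*$ is the annihilator of $I_2$ and $J$ is a complement. The pairing between $J$ and $I_2$ is then perfect. We set
\[
N\,:=\,(C\otimes W\otimes W)+(W\otimes C\otimes W)+(W\otimes W\otimes C)\ \subset\ W^{\otimes4}.
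\]

\begin{lemma}\label{criterion}
If $(J\otimes J)\cap N=0$, then the kernel of $S\otimes I_2\to I$ is generated by linear syzygies.
\end{lemma}

\begin{proof}
Let $\Lambda\subset V\otimes I_2$ be the space of linear syzygies. By Theorem \ref{koszul} (ii) we have to show that $f\otimes g-g\otimes f$ lies in $V\cdot\Lambda\subset S_2\otimes I_2$ for all $f,g\in I_2$.

Let $Q\subset V\otimes V$ be the annihilator of $C$, that is, the kernel of $V\otimes V\to R_2$. Multiplication in $S$ gives a map $\pi:Q\to I_2$. The annihilator of $N$ is
\[
T\,:=\,(Q\otimes V\otimes V)\cap(V\otimes Q\otimes V)\cap(V\otimes V\otimes Q)\ \subset\ Q\otimes Q.
\]
The map $\pi\otimes\pi:T\to I_2\otimes I_2$ is the transpose of $J\otimes J\to W^{\otimes4}/N$, so it is surjective by hypothesis. Choose $t\in T$ mapping to $f\otimes g$.

For $j=1,2,3$ let $t_j\in S_2\otimes I_2$ be obtained from $t$ by applying $\pi$ to the factors in positions $j,j+1$ and multiplying the two other factors in $S$. Then $t_1=g\otimes f$ and $t_3=f\otimes g$. In the same way, an element $u$ of
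$T':=(Q\otimes V)\cap(V\otimes Q)$
gives two elements $u_1,u_2\in V\otimes I_2$. They have the same image in $S_3$, so $u_2-u_1\in\Lambda$. Since $t\in T'\otimes V$, we obtain $t_2-t_1\in V\cdot\Lambda$. Since $t\in V\otimes T'$, we obtain $t_3-t_2\in V\cdot\Lambda$. The sum of these two elements is $f\otimes g-g\otimes f$.
\end{proof}

\begin{theorem}\label{N2}
Every ample line bundle $L$ on a complex flag variety $X=G/P$ satisfies $(N_2)$.
\end{theorem}

\begin{proof}
The ring $R=\bigoplus_{m\geq0}H^0(X,L^m)$ is Koszul by Theorem \ref{koszul} (i), so it is enough to verify the hypothesis of Lemma \ref{criterion}. By the Borel--Weil theorem $W$ is an irreducible $G$-module, of highest weight $\lambda$ say, and $C$ is the irreducible summand of highest weight $2\lambda$ of $W\otimes W$. We take for $J$ the $G$-invariant complement of $C$ in the symmetric tensors.

Let $(x_a)$ be a basis of the Lie algebra of $G$ which is orthonormal for the Killing form, and let $\rho$ be half the sum of the positive roots. As in Kostant's description of the quadrics, consider the operator
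\[
c\,:=\,(\lambda,\lambda)-\sum_ax_a\otimes x_a
\]
on $W\otimes W$. It commutes with the exchange of the factors. On an irreducible summand of highest weight $\mu$ it acts by the scalar
$\frac12(2\lambda-\mu,\,2\lambda+\mu+2\rho)$. This is zero for $\mu=2\lambda$. Otherwise it is positive, since $2\lambda-\mu$ is a non-empty sum of positive roots. Hence, for a Hermitian product on $W$ invariant under a maximal compact subgroup, $c$ is positive semidefinite with kernel $C$, and it restricts to an automorphism of $J$.

Let $c_{ij}=c_{ji}$ denote $c$ acting in positions $i,j$ of $W^{\otimes4}$. For distinct $i,j,k$, the sum $c_{ik}+c_{jk}$ acts in positions $i,j$ through the diagonal action of the Lie algebra. Therefore:
\begin{itemize}
\item[$(*)$] $c_{ik}+c_{jk}$ commutes with $c_{ij}$ and, for every submodule $E\subset W\otimes W$, it preserves the space of tensors which lie in $E$ in positions $i,j$.
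\end{itemize}
Let $\sigma$ and $\tau$ exchange positions $1,2$ and positions $2,3$, respectively. Define
\[
D:=c_{13}+c_{14}+c_{23}+c_{24},\qquad
\Phi:=(1+\sigma)\Big(c_{12}(c_{23}+c_{24})-\tau\,c_{13}c_{34}\,(1-\sigma)\Big).
\]
If $\sigma t=t$, then the second term in the bracket kills $t$, and we get
\begin{equation}\label{sym}
\Phi t\,=\,c_{12}Dt\,=\,Dc_{12}t.
\end{equation}
We claim that
\begin{equation}\label{claim}
\Phi(N)\ \subset\ W\otimes W\otimes C.
\end{equation}
We check this on the three summands of $N$.

If $t\in C\otimes W\otimes W$, then $\sigma t=t$ and $c_{12}t=0$. Thus $\Phi t=0$ by \eqref{sym}.

If $t\in W\otimes W\otimes C$, then $c_{34}(1-\sigma)t=0$. Thus $\Phi t=(1+\sigma)c_{12}(c_{23}+c_{24})t$, which lies in $W\otimes W\otimes C$ by $(*)$.

If $t\in W\otimes C\otimes W$, then $\tau t=t$ and $c_{23}t=0$. It follows that
\[
c_{12}(c_{23}+c_{24})t\,=\,c_{12}c_{24}t\,=\,\tau\,c_{13}c_{34}t,
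\]
so these two terms cancel in $\Phi t$. Using $c_{13}c_{34}\sigma=\sigma c_{23}c_{34}$ and $\sigma\tau\sigma=\tau\sigma\tau$, we are left with
\[
\Phi t\,=\,(1+\sigma)\tau\sigma\,c_{23}c_{34}t\,=\,\tau\sigma(1+\tau)\,c_{23}c_{34}t\,=\,\tau\sigma\,c_{23}(c_{34}+c_{24})t.
\]
By $(*)$ this equals $\tau\sigma(c_{34}+c_{24})c_{23}t=0$. The claim is proved.

Now let $t\in(J\otimes J)\cap N$, and set $t':=c_{12}t\in J\otimes J$. By \eqref{sym} we have $\Phi t=Dt'$. The operator $D$ preserves $J\otimes W\otimes W$ and $W\otimes W\otimes J$ by $(*)$, hence also their intersection $J\otimes J$. Comparing with \eqref{claim} and recalling that $J\cap C=0$, we find $Dt'=0$. The four summands of $D$ are positive semidefinite, so each of them kills $t'$. From $c_{23}t'=0$ we get $\tau t'=t'$, because $C$ consists of symmetric tensors. Then
\[
c_{12}t'\,=\,\tau\,c_{13}\,\tau t'\,=\,\tau\,c_{13}t'\,=\,0.
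\]
Since $c_{12}$ is invertible on $J\otimes J$, we conclude that $t'=0$ and $t=0$.
\end{proof}

\begin{rmk}\label{sharp}
Theorem \ref{N2} is optimal in two respects. The Grassmannian $\mathrm{Gr}(2,5)\subset\mathbb P^9$ has the resolution
\[
0\longrightarrow S(-5)\longrightarrow S(-3)^5\longrightarrow S(-2)^5\longrightarrow S,
\]
so it fails $(N_3)$. Moreover, in characteristic two the Pl\"ucker quadrics of $\mathrm{Gr}(2,8)$ have a non-linear minimal syzygy \cite{Ku}.
\end{rmk}

\subsection{The general case}

\begin{theorem}\label{main}
Let $L_1,\ldots,L_p$, with $p\geq1$, be ample line bundles on a complex flag variety $X=G/P$. Then $L_1\otimes\cdots\otimes L_p$ satisfies $(N_{p+1})$. If $p\geq2$, so does its restriction to any Schubert variety.
\end{theorem}

\begin{proof}
Write $L:=L_1\otimes\cdots\otimes L_p=A^\bd$ and $d:=e(L)\geq p$. If $d=1$ we apply Theorem \ref{N2}. Assume $d\geq2$, and let $Z$ be a Schubert variety. We prove $(N_{d+1})$ for $L|_Z$. Since $2d\geq d+1$, Theorem \ref{twisted} gives all the required vanishings except that of
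\[
K_{d+1,2}(Z,L)\,=\,K_{d+1,1}(Z,L;L).
\]
For this group we use Lemma \ref{transfer} with $\bb=\bd$ and with $d+1$ in place of $p$. The condition for $i=0$ reads $K_{d+1,2}(Y,\sO_Y(\bd))=0$, and it holds by Theorem \ref{product} (ii). For $i\geq1$ we have $i(d-1)\geq1$, so \eqref{ineq} gives
$\bd+i\bd-\ba\geq(d+1-i)\one$,
and the condition holds by Lemma \ref{ambient}.
\end{proof}

In weight one the range of Theorem \ref{twisted} is exact, and by duality this determines where one row of the Betti table stops.

\begin{cor}\label{end}
Let $L$ be an ample line bundle on a complex flag variety $X$ of dimension $n$, and set $r:=h^0(X,L)-1$.
\begin{itemize}
\item[(i)] Let $B$ be nef, $b:=e(B)$, and assume that $B\cdot\ell_j=b$ and $L\cdot\ell_j\geq b+2$ for some $j$. Then the least $p$ with $K_{p,1}(X,B;L)\neq0$ is $b+1$.
\item[(ii)] If $n\geq2$ and $\omega_X\otimes L$ is nef, then the largest $p$ with $K_{p,n-1}(X,L)\neq0$ is
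\[
r-n-1-e(\omega_X\otimes L).
\]
\end{itemize}
\end{cor}

\begin{proof}
(i) By Theorem \ref{twisted} we need only show that $K_{b+1,1}(X,B;L)\neq0$. Let $\alpha$ be the simple root corresponding to $\ell_j$. Choose a cocharacter $\chi$ which is zero on $\alpha$ and positive on the other simple roots. If $E$ is a nef line bundle and $H^0(X,E)^*$ has highest weight $\nu$, then the largest weight of $\chi$ on this module is $\langle\nu,\chi\rangle$. The corresponding weight space is the $\mathfrak{sl}_2(\alpha)$-module generated by the highest weight vector, namely $H^0(\ell_j,E)^*$. These largest weights are additive in $E$, so the dual Koszul complex of $\ell_j$ is a weight space of the dual Koszul complex of $X$. Hence $K_{b+1,1}(\ell_j,B;L)$ is a direct summand of $K_{b+1,1}(X,B;L)$. On $\ell_j\simeq\mathbb P^1$ the kernel bundle of $L|_{\ell_j}$ is a sum of $L\cdot\ell_j\geq b+2$ copies of $\sO(-1)$. By \eqref{H1} our summand is a non-empty sum of copies of $H^1(\mathbb P^1,\sO(-2))$.

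(ii) We have $H^i(X,L^m)=0$ for $0<i<n$ and all $m\in\mathbb Z$. Green's duality theorem \cite[Theorem (2.c.6)]{Gr1} therefore gives
\[
K_{p,n-1}(X,L)^*\ \simeq\ K_{r-n-p,2}(X,\omega_X;L)\ =\ K_{r-n-p,1}(X,\omega_X\otimes L;L).
\]
The tangent bundle of $X$ is globally generated, so $\omega_X\cdot\ell_j\leq-2$ for every $j$. Thus (i) applies to $B=\omega_X\otimes L$.
\end{proof}

We do not determine the exact number of linear steps. Theorem \ref{main} is sharp for $p=1$ by Remark \ref{sharp}, but we do not expect it to be sharp for larger $p$: on $\mathbb P^n$ with $n\geq2$ and $p\geq3$, the value predicted by G. Ottaviani and R. Paoletti \cite{OP} is $3p-3$. Lemma \ref{transfer} and \eqref{2i} show that better vanishing ranges for the twisted Koszul cohomology of products of projective spaces would carry over to all flag varieties and their Schubert varieties.

\end{document}
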